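\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lv}{\underline{v}}

\title{\textbf{The Gang of Four with Noisy Private Signals}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finitely repeated two-player games in which each player sees only a noisy private signal of the other's action. We prove an incomplete-information folk theorem for such games. In generic stage games that have a pure Nash equilibrium, and under a weak identification condition, an arbitrarily small probability of a commitment type sustains every strictly individually rational average of enforceable action profiles. The signals may be very noisy and highly correlated, and no communication is needed. When players observe their own payoffs, the result covers the efficient frontier, even with binary signals. The equilibria are exact, and with high probability rational players follow a deterministic path until near the end.
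\end{abstract}

\section{Introduction}

Many relationships have a known end date, and in many of them the parties cannot see what the other side does. Two firms whose patents will expire may cut prices in secret, and each must infer its rival's conduct from its own sales. The classical explanation of cooperation before a deadline is due to \citet{KMRW}, the ``gang of four'': a small doubt about the opponent's rationality is enough to stop backward induction. \citet{FM} turned this observation into a folk theorem. Both arguments use perfect monitoring. A player who deviates is seen to do so, loses his reputation at once, and knows that he has lost it.

We ask whether the folk theorem survives when signals are private and noisy. Two things go wrong. First, a player who expects cooperation will blame bad signals on chance, so he has little reason to start a costly punishment. Second, after some unusual signals he may conclude that his opponent has given up on him, and stop cooperating. His opponent then has a reason to stop after somewhat less unusual signals, and so on. A small probability of a commitment type does not obviously halt this contagion, because the stakes between rational players are much larger than anything that type can offer.

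Our first result shows that the folk theorem survives. Call an action profile strictly enforceable if every deviation from it either changes the distribution of the opponent's signal or hurts the deviator. Take any strictly individually rational average of such profiles. For any prior probability of a commitment type and any long enough horizon, we find commitment types and a sequential equilibrium that approximate this payoff. We require that signals have full support, that any two mixed actions can be told apart by some action of the opponent, and a condition on the stage game that holds generically when it has a pure equilibrium. In the prisoner's dilemma, any informative full-support monitoring will do.

In our equilibria, two rational players follow a fixed sequence of actions until near the end, with probability close to one. Our second result shows that enforceability is necessary for such behavior, so that for generic payoffs the first result is tight up to the boundary of individual rationality. Our third result shows that enforceability does not restrict the efficient frontier when players observe their own payoffs. Efficiency is then possible even if there are many actions and only two signals.

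The main technical step is a Forgery Lemma. If a rational player deviates only after a very rare set of private histories, then a commitment type can reproduce that behavior far more often, by altering a few of its own signals and acting on the altered record. The opponent cannot detect the alteration, even if the record is later disclosed in full. He therefore attributes the deviation to the commitment type, and that type can make it worth his while to punish.

\medskip
\noindent\textbf{Related Literature.}
The closest result is the two-player incomplete-information folk theorem of \citet{FM}, which assumes perfect monitoring. As they do, we tailor the commitment types to the target payoff and prove that a suitable equilibrium exists. \citet{FKL} use rare types to rationalize behavior after deviations more generally. Work on reputation under noise has mostly concerned infinite horizons and one-sided uncertainty, and has studied payoff bounds \citep{FL92,CFLP} or the eventual loss of reputation \citep{CMS}. For finite horizons and complete information, \citet{BvD} study a two-period game with private signals, and \citet{HR} extend the folk theorem of \citet{BK} to public signals. These results rely on multiple stage equilibria, and so do not cover the prisoner's dilemma.

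For infinitely repeated games with private monitoring, folk theorems are known when signals are almost perfect \citep{EV,HO} or, in the prisoner's dilemma, conditionally independent \citep{Mat}. The most general published result is that of \citet{Sug}, for generic monitoring with sufficiently many signals. Where one of these belief-free constructions applies, one can presumably truncate it and let a commitment type deliver the final continuation payoffs. That route inherits their restrictions on signals. Our proof uses none of these constructions and covers monitoring structures that they exclude. The contagion described above is related to the coordination failure in \citet{MM}.

If players need only optimize approximately, statistical tests sustain cooperation under weak conditions \citep{Rad,FL91}. The role of undetectable deviations and of observed payoffs goes back to that work and to \citet{Leh}. We obtain exact optimization, at the price of a small probability of a commitment type.

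We borrow several tools. Rewards that are linear in accumulated signals, combined with a fixed point that leaves play after rare histories unspecified, appear in \citet{FGHS}. The idea of checking a player through rare secret changes in someone else's action is due to \citet{Rah}. The fact that tampering with a fraction $s$ of the steps of a random process can raise a probability from $p$ to $p^{1-s}$ was proved for random walks by \citet{HSS}, following \citet{ABKLP}; see also \citet{ACMPS}. The Forgery Lemma adds that such tampering can be hidden from an observer with correlated signals.

\section{Model}

\subsection{Players, types, actions, and signals}

Two players interact in periods $t=1,\dots,T$. We write $i$ for either player and $j$ for the other. In each period they simultaneously choose actions from finite sets $A_1$ and $A_2$. Given the profile $a\in A=A_1\times A_2$, a pair of signals $(y_1,y_2)$ is drawn from a distribution $q(\cdot\mid a)$ on a finite set $Y_1\times Y_2$, independently of the past. We denote its marginals by $q_1$ and $q_2$. Player $i$ observes only $a_i$ and $y_i$.

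Each player is, independently, a \emph{commitment type} with probability $\varepsilon$ and a \emph{normal type} otherwise. Types are private. There is no communication and no public randomization.

\subsection{Strategies}

A pure strategy maps a player's past actions and signals into actions. The commitment type of player $i$ follows a fixed mixed strategy $\mu_i$, and the normal type chooses his mixed strategy freely. By Kuhn's theorem we may use mixed and behavior strategies interchangeably. We call the resulting game $\Gamma(T,\varepsilon,\mu)$.

\subsection{Payoffs}

The stage payoff is $u_i:A\to[0,1]$. Both $u$ and $q$ extend linearly to mixed actions. A normal type maximizes the expected average of his stage payoffs. His minmax value is
\[
\lv_i=\min_{\alpha_j\in\Delta(A_j)}\ \max_{a_i\in A_i}u_i(a_i,\alpha_j),
\]
and $m_j$ denotes a minimizer. A payoff vector $v$ is \emph{individually rational} if $v_i\ge\lv_i$ for both players, and \emph{strictly} so if both inequalities are strict. It is \emph{feasible} if it lies in the convex hull of $u(A)$.

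\section{Discussion of Model Assumptions}

We maintain three assumptions.

\begin{assumption}[Noise]\label{a1}
$q(y_1,y_2\mid a)>0$ for all $y_1$, $y_2$ and $a$.
\end{assumption}

No signal proves that a deviation occurred, and no signal is public. The assumption allows any amount of noise and any imperfect correlation between the two signals.

\begin{assumption}[Identification]\label{a2}
For each player $j$ and any two distinct mixed actions $\alpha_j,\alpha_j'$, there is an action $a_i$ such that $q_i(\cdot\mid a_i,\alpha_j)\ne q_i(\cdot\mid a_i,\alpha'_j)$.
\end{assumption}

The action $a_i$ may depend on the pair being compared. The usual individual full rank condition asks that every $a_i$ work, which requires $|Y_i|\ge|A_j|$. Assumption \ref{a2} holds for generic $q$ as soon as $|A_j|\le |A_i|(|Y_i|-1)+1$ for both players. With equally many actions on both sides, two signals suffice.

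\begin{assumption}[Endgame]\label{a3}
The stage game has a Nash equilibrium $\alpha^*$ with the following property. Each player $i$ has a mixed action $\alpha_i^\circ$ such that $\alpha_j^*$ is a best reply to $\alpha_i^\circ$ and
\[
\gamma_j:=u_j(\alpha_i^\circ,\alpha_j^*)-u_j(\alpha^*)\neq0 .
\]
\end{assumption}

This holds whenever there is a strict equilibrium at which each player can change the other's payoff: take $\alpha_i^\circ$ close to $\alpha_i^*$. It therefore holds in the prisoner's dilemma, and in generic games that have a pure equilibrium. It lets a commitment type raise or lower the opponent's payoff in the last periods without changing how he wants to play. \citet{FM} need no such assumption under perfect monitoring, and we do not know whether it can be dropped here.

\section{Equilibrium Characterization}

\subsection{Equilibrium Concept}

We study sequential equilibria in which play between normal types is almost deterministic.

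\begin{definition}\label{d1}
A payoff vector $v$ is \textbf{attainable} if the following holds for all $\varepsilon,\theta\in(0,1)$ and all sufficiently large $T$. There are commitment strategies $\mu$, a sequential equilibrium of $\Gamma(T,\varepsilon,\mu)$, and a \emph{path} of pure profiles $\bar a^1,\dots,\bar a^N$ with $(1-\theta)T\le N\le T$, such that
\begin{enumerate}
\item each normal type's expected average payoff is within $\theta$ of $v_i$;
\item if both players are normal, they play $\bar a^1,\dots,\bar a^N$ in the first $N$ periods with probability at least $1-\theta$.
\end{enumerate}
\end{definition}

\subsection{Characterization}

\begin{definition}
A mixed action $\alpha_i\neq a_i$ is an \textbf{undetectable deviation} from $a\in A$ if $q_j(\cdot\mid\alpha_i,a_j)=q_j(\cdot\mid a)$. The profile $a$ is \textbf{enforceable} if $u_i(\alpha_i,a_j)\le u_i(a)$ for every undetectable deviation of either player. It is \textbf{strictly enforceable} if these inequalities are strict.
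\end{definition}

Let $V^e$ and $V^s$ be the convex hulls of the payoffs of the enforceable and the strictly enforceable profiles.

\begin{theorem}\label{t1}
Every strictly individually rational $v\in V^s$ is attainable. Moreover, the probability that two normal types leave the path can be kept below $4\exp(-T^{3/4})$.
\end{theorem}

If there are no undetectable deviations, every profile is strictly enforceable, and we get a full folk theorem.

\begin{corollary}\label{c1}
Suppose that, for each $a$ and $i$, the distribution $q_j(\cdot\mid a)$ is not a convex combination of the distributions $q_j(\cdot\mid b,a_j)$, $b\ne a_i$. Then every feasible, strictly individually rational payoff is attainable.
\end{corollary}

Individual full rank implies both this hypothesis and Assumption \ref{a2}. In the prisoner's dilemma, Corollary \ref{c1} thus applies to every full-support monitoring structure in which a player's signal distribution, given either of his own actions, depends on his opponent's action.

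The next result is a converse to Theorem \ref{t1}.

\begin{theorem}\label{t2}
Every attainable payoff is individually rational and lies in $V^e$. For each $q$, we have $V^e=V^s$ for all payoff functions outside a finite union of hyperplanes.
\end{theorem}

\subsection*{Explanation of the Proof}

We divide the game into a main phase of $K$ long blocks and an endgame that takes a small share of the horizon. In the endgame, normal types play $\alpha^*$, while commitment types use Assumption \ref{a3} to make what amount to payments. These payments can be large relative to a block, although they are small relative to the whole game.

Most of the time the commitment type is a \emph{bookkeeper}. It copies the normal type during the main phase and then pays according to the signals it has seen. This deters small deviations. Large deviations must be punished by the normal opponent. To motivate him, the commitment type is occasionally a \emph{forger}, which imitates the normal type's deviations. A forger of rank $k$ does so until the end of block $k$ and then returns to the path. It reimburses the cost of punishing it, and it fines an opponent who was too lenient in block $k$. Each rank is much less likely than the one before, so a player who is facing a deviation always expects it to end soon.

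We do not write down the normal strategies. We restrict each normal type to leave the path unprovoked with probability at most $p=\exp(-T^{3/4})$, and take a fixed point. Three steps show that the restriction is slack.

\textbf{Step 1} is the Forgery Lemma. A forger replaces a fraction $s=T^{-2/3}$ of its signals with ones that make a deviation more likely. Since $s\log(1/p)=T^{1/12}$, this can multiply the probability of a deviation by any power of $T$. Since $s^2T\to0$, the opponent cannot detect the replacements. This step needs signals to be private.

\textbf{Step 2} shows that a normal player nearly always gives forgers the response that they pay for. By Step 1, he responds in the same way to a normal opponent who deviates.

\textbf{Step 3} shows that, given this response, a normal player who deviated with probability $p$ would gain by not deviating. So the restriction does not bind. Because payoffs are linear in mixed strategies, the fixed point is an equilibrium of the unrestricted game.

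\section{Environments with Coarse Signals}

With many actions and few signals, most profiles admit undetectable deviations, and Corollary \ref{c1} does not apply. Efficiency may still be attainable. Say that \emph{payoffs are observed} if there are functions $r_i$ with $u_i(a)=\E[r_i(a_i,y_i)\mid a]$, as when a firm's profit is determined by its own price and sales.

\begin{theorem}\label{t3}
Suppose that payoffs are observed, and that no unilateral change of pure action leaves both payoffs unchanged. Then every Pareto efficient feasible payoff that is strictly individually rational is attainable. Moreover, Assumption \ref{a2} holds automatically if, for each $i$, the vectors $u_i(\cdot,a_j)$, $a_j\in A_j$, are affinely independent.
\end{theorem}

An undetectable deviation does not affect the opponent's payoff, so at an efficient profile it cannot help the deviator. The last condition in the theorem concerns only the stage game, and it is generic when the numbers of actions differ by at most one. For such generic games with a pure equilibrium, efficiency is attainable under \emph{every} full-support monitoring structure in which payoffs are observed.

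\section{Concluding Remarks}

A small amount of incomplete information can sustain cooperation before a deadline even if no deviation is ever seen and no history is ever public. The result has limits. Our commitment types depend on the horizon and are far more elaborate than tit-for-tat, and the horizon that the proof requires is very long. Unlike \citet{KMRW}, we do not show that all equilibria are cooperative. We leave open games that violate Assumption \ref{a3}, payoffs outside $V^e$ that might be reached by mixing on the path, and games with three or more players, where several normal players must agree on when to punish.

\begin{thebibliography}{99}\small
\bibitem[Austrin et al.(2014)]{ACMPS} Austrin, P., K.-M. Chung, M. Mahmoody, R. Pass, and K. Seth (2014). On the impossibility of cryptography with tamperable randomness. \emph{CRYPTO 2014}.
\bibitem[Azar et al.(1996)]{ABKLP} Azar, Y., A. Broder, A. Karlin, N. Linial, and S. Phillips (1996). Biased random walks. \emph{Combinatorica} 16.
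\bibitem[Beno\^{\i}t and Krishna(1985)]{BK} Beno\^{\i}t, J.-P., and V. Krishna (1985). Finitely repeated games. \emph{Econometrica} 53.
\bibitem[Bhaskar and van Damme(2002)]{BvD} Bhaskar, V., and E. van Damme (2002). Moral hazard and private monitoring. \emph{Journal of Economic Theory} 102.
\bibitem[Celentani et al.(1996)]{CFLP} Celentani, M., D. Fudenberg, D. Levine, and W. Pesendorfer (1996). Maintaining a reputation against a long-lived opponent. \emph{Econometrica} 64.
\bibitem[Cripps et al.(2007)]{CMS} Cripps, M., G. Mailath, and L. Samuelson (2007). Disappearing private reputations in long-run relationships. \emph{Journal of Economic Theory} 134.
\bibitem[Ely and V\"alim\"aki(2002)]{EV} Ely, J., and J. V\"alim\"aki (2002). A robust folk theorem for the prisoner's dilemma. \emph{Journal of Economic Theory} 102.
\bibitem[Fong et al.(2011)]{FGHS} Fong, K., O. Gossner, J. H\"orner, and Y. Sannikov (2011). Efficiency in a repeated prisoners' dilemma with imperfect private monitoring. Working paper.
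\bibitem[Freedman(1975)]{Fre} Freedman, D. (1975). On tail probabilities for martingales. \emph{Annals of Probability} 3.
\bibitem[Fudenberg et al.(1988)]{FKL} Fudenberg, D., D. Kreps, and D. Levine (1988). On the robustness of equilibrium refinements. \emph{Journal of Economic Theory} 44.
\bibitem[Fudenberg and Levine(1991)]{FL91} Fudenberg, D., and D. Levine (1991). An approximate folk theorem with imperfect private information. \emph{Journal of Economic Theory} 54.
\bibitem[Fudenberg and Levine(1992)]{FL92} Fudenberg, D., and D. Levine (1992). Maintaining a reputation when strategies are imperfectly observed. \emph{Review of Economic Studies} 59.
\bibitem[Fudenberg and Maskin(1986)]{FM} Fudenberg, D., and E. Maskin (1986). The folk theorem in repeated games with discounting or with incomplete information. \emph{Econometrica} 54.
\bibitem[Haslegrave et al.(2022)]{HSS} Haslegrave, J., T. Sauerwald, and J. Sylvester (2022). Time dependent biased random walks. \emph{ACM Transactions on Algorithms} 18. arXiv:2006.02475.
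\bibitem[H\"orner and Olszewski(2006)]{HO} H\"orner, J., and W. Olszewski (2006). The folk theorem for games with private almost-perfect monitoring. \emph{Econometrica} 74.
\bibitem[H\"orner and Renault(2023)]{HR} H\"orner, J., and J. Renault (2023). A folk theorem for finitely repeated games with public monitoring. TSE Working Paper 23-1473.
\bibitem[Kreps et al.(1982)]{KMRW} Kreps, D., P. Milgrom, J. Roberts, and R. Wilson (1982). Rational cooperation in the finitely repeated prisoners' dilemma. \emph{Journal of Economic Theory} 27.
\bibitem[Lehrer(1992)]{Leh} Lehrer, E. (1992). Two-player repeated games with nonobservable actions and observable payoffs. \emph{Mathematics of Operations Research} 17.
\bibitem[Mailath and Morris(2006)]{MM} Mailath, G., and S. Morris (2006). Coordination failure in repeated games with almost-public monitoring. \emph{Theoretical Economics} 1.
\bibitem[Matsushima(2004)]{Mat} Matsushima, H. (2004). Repeated games with private monitoring: two players. \emph{Econometrica} 72.
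\bibitem[Radner(1981)]{Rad} Radner, R. (1981). Monitoring cooperative agreements in a repeated principal-agent relationship. \emph{Econometrica} 49.
\bibitem[Rahman(2012)]{Rah} Rahman, D. (2012). But who will monitor the monitor? \emph{American Economic Review} 102.
\bibitem[Sekiguchi(1997)]{Sek} Sekiguchi, T. (1997). Efficiency in repeated prisoner's dilemma with private monitoring. \emph{Journal of Economic Theory} 76.
\bibitem[Sugaya(2022)]{Sug} Sugaya, T. (2022). Folk theorem in repeated games with private monitoring. \emph{Review of Economic Studies} 89.
\end{thebibliography}

\appendix
\section{Appendix: Proofs}

\subsection{Sufficiency: Toward a Proof of Theorem \ref{t1}}

Fix a strictly individually rational $v\in V^s$ and $\varepsilon,\theta\in(0,1)$. In this subsection payoffs are sums rather than averages, and $\E[X;E]$ means $\E[X\one_E]$.

\subsubsection{Parameters, scores, and payments}

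\begin{claim}\label{cl:score}
There are $g>0$ and $\bar x\ge1$ with the following property. For every strictly enforceable $a$ and every $j$, there is $x_j^a:Y_j\to[-\bar x,\bar x]$ such that $\E[x_j^a\mid a]=0$ and
\[
u_i(b,a_j)+\E[x_j^a\mid b,a_j]\le u_i(a)-g\qquad\text{for all }b\in A_i\setminus\{a_i\}.
\]
\end{claim}

\begin{proof}
The vectors $\big(u_i(\alpha,a_j)-u_i(a),\,q_j(\cdot\mid\alpha,a_j)-q_j(\cdot\mid a)\big)$, for $\alpha\in\Delta(A_i\setminus\{a_i\})$, form a compact convex set that misses the ray $[0,\infty)\times\{0\}$. By strict separation, some linear functional $(w,x)$ with $w\ge0$ is negative on this set. By compactness we may increase $w$ slightly, and then rescale so that $w=1$. Subtract from $x$ its mean under $a$. The bounds are uniform because $A$ is finite.
\end{proof}

Let $d=\min_i(v_i-\lv_i)$ and $\gamma=\min_j|\gamma_j|$. Define constants, independent of $T$, by
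\[
\ell=\lceil 2/d\rceil,\quad B=\bar x+3,\quad C_0=2\ell+B+5,\quad K=\Big\lceil \frac{8C_0}{\gamma\varepsilon\theta}\Big\rceil,\quad \eta=\min\Big\{\frac d5,\frac1{7K}\Big\}.
\]
The \emph{main phase} consists of $K$ blocks of $M=\lceil(1-\theta)T/K\rceil$ periods. It has $N=KM$ periods, and the \emph{endgame} has $L=T-N$. The \emph{predecessors} of block $k$ are the blocks $b\ge1$ with $k-\ell\le b<k$. The path repeats in each block one sequence of strictly enforceable profiles, chosen so that the payoff of a block is $U=Mv+O(1)$. Set
\[
p=\exp(-T^{3/4}),\qquad s=T^{-2/3},\qquad \Lambda=T^{3K+3},\qquad \beta_k=T^{-3k},\qquad \beta=\sum_{k=1}^K\beta_k .
\]

Throughout, $T$ is large. The letters $C$ and $c$ denote positive constants that may change from line to line but depend neither on $T$ nor on the strategies. A quantity is \emph{negligible} if it is at most $\exp(-cT^{1/3})$. We use one concentration bound \citep{Fre}. If martingale differences are bounded by $\rho$ in absolute value and their conditional variances sum to at most $V$, then their sum has absolute value at least $z$ with probability at most
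\begin{equation}\label{eq:freedman}
2\exp\big(-z^2/(2V+2\rho z)\big).
\end{equation}

In the endgame, normal types play $\alpha^*$. We say that the commitment type of $i$ \emph{pays} $e$ if it plays $\alpha_i^\circ$ throughout the endgame with probability $\frac12+e/(\gamma_jL)$, and plays $\alpha_i^*$ throughout otherwise. Since $M\le T/K$ and $L\ge\theta T/2$, this is possible whenever $|e|\le 2C_0M/\varepsilon$. Whatever $j$ believes, it is optimal for him to play $\alpha^*_j$ throughout the endgame. Against this type he then earns $e$ plus a constant. So from now on we consider only the main phase and the payments, and a strategy means a strategy for the main phase.

Write $a^t$ and $y^t$ for the actions and signals in period $t$. Player $j$ records the \emph{score} $x_{j,t}=x_j^{\bar a^t}(y_j^t)$ if $a_j^t=\bar a_j^t$, and $x_{j,t}=0$ otherwise. Let $\xi_{j,t}(a)$ be its mean when $a$ is played. Then $\xi_{j,t}(a)=0$ if $a_i=\bar a_i^t$ or $a_j\ne\bar a_j^t$, and
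\begin{equation}\label{eq:score}
u_i(a)-u_i(\bar a^t)+\xi_{j,t}(a)\le-g\,\one\{a_i\ne\bar a_i^t\}\qquad\text{if }a_j=\bar a_j^t .
\end{equation}
Let $X_{j,k}$ be the sum of $j$'s scores in block $k$. Player $j$ \emph{flags} block $k$ if $X_{j,k}\le-\eta M$. A block is \emph{quiet} for $j$ if he has flagged none of its predecessors. Let $\omega_j$ be the first period of a quiet block in which $j$ does not play his path action. Times that never occur are set to $\infty$.

\subsubsection{Accounts and lapses}

Fix $n\in\{0,\dots,K\}$. The \emph{account} that $j$ keeps for $i$ after block $n$ is
\[
\pi=\begin{cases}-BM&\text{if $j$ flags some block $k>n$,}\\ \min\{\sum_{k>n}X_{j,k},\,M\}&\text{otherwise.}\end{cases}
\]
Note that $|\pi|\le BM$. Let $\zeta$ be the last period of the first block $k>n$ that $j$ flags, with $\zeta=N$ if there is none. Define
\[
\Pi=\sum_{t>nM}\big[u_i(a^t)-u_i(\bar a^t)\big]+\pi,\qquad
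Z_t=\sum_{nM<r\le\min\{t,\zeta\}}\one\{a_j^r=\bar a_j^r\}\big[u_i(a^r)-u_i(\bar a^r)+x_{j,r}\big].
\]

\begin{claim}\label{cl:account}
\begin{enumerate}
\item[(a)] Given the past and $a^t$, the mean of $Z_t-Z_{t-1}$ is nonpositive. It is zero if $i$ follows the path in period $t$. It is at most $-g$ if $nM<t\le\zeta$ and $j$ follows the path in period $t$ but $i$ does not.
\item[(b)] If $j$ follows the path in periods $nM+1,\dots,\zeta$ and $\sum_{t>\zeta}[u_i(a^t)-u_i(\bar a^t)]\le2M$, then $\Pi\le Z_N$.
\item[(c)] If both follow the path after block $n$ and $|X_{j,k}|<\eta M$ for all $k>n$, then $\Pi=Z_N=\sum_{k>n}X_{j,k}$.
\end{enumerate}
\end{claim}

\begin{proof}
Part (a) follows from \eqref{eq:score}, and part (c) from $K\eta\le1$. Part (b) is immediate if no block is flagged. Otherwise the scores from period $nM+1$ to $\zeta$ sum to at least $-K\eta M-\bar xM$, so $Z_N-\Pi\ge-(1+\bar x)M-2M+BM=0$.
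\end{proof}

To describe how $j$ treats $i$ in block $k$, define the following sums over that block:
\[
G_k=\sum_tu_i(a^t),\qquad D_k=\sum_t\one\{a_j^t\ne\bar a_j^t\},\qquad S_k=\sum_t\xi_{j,t}(a^t).
\]
We say that $j$ \emph{lapses} in block $k$ if $G_k>(\lv_i+2\eta)M$ and, in addition, either $D_k>2\eta M$ or $S_b\le-5\eta M$ for some predecessor $b$ of $k$.

\begin{claim}\label{cl:lapse}
If $j$ never lapses, then $\sum_{k>n}(G_k-U_i)\le2M$ for every $n$.
\end{claim}

\begin{proof}
Call block $k$ \emph{low} if $G_k\le(\lv_i+2\eta)M$. A low block has $G_k-U_i\le-dM/2$. Any other block has $D_k\le2\eta M$, so \eqref{eq:score} gives $G_k-U_i\le-S_k+2\eta M$. If $S_k>-5\eta M$, this is at most $7\eta M$.

Each remaining block has $G_k-U_i\le M$, and the next $\ell$ blocks are low, as far as they exist. These runs of $\ell+1$ blocks are disjoint, because only the first block of a run is not low. A complete run contributes at most $M-\ell dM/2\le0$, and at most one run is incomplete. The total is thus at most $M+7\eta KM\le2M$.
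\end{proof}

\subsubsection{Restricted strategies}

Given mixed strategies $\sigma_1,\sigma_2$, define \emph{idle play} as follows. Draw pure strategies $z_1\sim\sigma_1$ and $z_2\sim\sigma_2$ and signals $y^t\sim q(\cdot\mid\bar a^t)$, all independently, and let both players take their path actions regardless. Denote its law by $\P_0$. In idle play, let
\begin{itemize}
\item $\delta_i$ be the first period in which $z_i$ prescribes an action off the path;
\item $\nu_i$ be the first period $t$ such that the sum of $i$'s scores, from the start of the current block through $t$, has absolute value at least $\eta M/4$;
\item $\chi_i=\min\{\delta_i,\nu_i\}$.
\end{itemize}
We couple every play considered below with idle play, using the idle signals until someone first takes an action off the path. When we condition on the past, we include the pure strategies that were drawn. Thus the events $\{\delta_i=t\}$, $\{\chi_i\ge t\}$ and $\{\omega_i=t\}$ do not depend on signals from period $t$ on.

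Define
\[
\varphi(\sigma_i)=\P_0(\delta_i<\infty,\ \delta_i\le\nu_i),\qquad \Sigma_i=\{\sigma_i:\varphi(\sigma_i)\le p\}.
\]
The function $\varphi$ is linear, so $\Sigma_i$ is compact and convex. It contains the strategy that always follows the path. By \eqref{eq:freedman} and a union bound,
\begin{equation}\label{eq:chi}
\P_0(\nu_i<\infty)\le e^{-cT},\qquad\text{and so}\qquad\P_0(\chi_i<\infty)\le2p\quad\text{for }\sigma_i\in\Sigma_i.
\end{equation}

The \emph{standard rule} for $j$ draws each action in block $k$ independently from $m_j$ if $X_{j,b}\le-3\eta M$ for some predecessor $b$, and follows the path otherwise. Let $\tau_k$ be the first period of block $k$ if $\omega_j$ has not occurred in an earlier block, and $\tau_k=\infty$ otherwise. A \emph{switching time} $\tau$ is one of $\tau_1,\dots,\tau_K,\omega_j$. The strategy $\sigma_j^\tau$ draws $z_j\sim\sigma_j$, follows it before period $\tau$, and uses the standard rule from period $\tau$ on.

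We record two properties. First, $\sigma_j^\tau$ follows the path in every quiet block whenever $\tau<\infty$, because then $\tau\le\omega_j$. Second, in idle play the standard rule prescribes the path through period $\nu_j$. Hence $\varphi(\sigma_j^\tau)\le\varphi(\sigma_j)$, and both $\sigma_j$ and $\sigma_j^\tau$ follow the path before period $\chi_j$ as long as $i$ has done so.

\subsubsection{The commitment type}

Fix $\sigma_i\in\Sigma_i$. Player $i$ is a \emph{bookkeeper} with probability $\varepsilon-\beta$, and a \emph{forger of rank $k$} with probability $\beta_k$, for $k=1,\dots,K$. The strategy $\mu_i$ is the corresponding mixture.

The bookkeeper plays $\sigma_i$, keeps an account $\pi$ for $j$ with $n=0$, and pays $\pi(1-\beta)/(\varepsilon-\beta)$. This is at most $2BM/\varepsilon$ in absolute value. For player $j$, the normal type and the bookkeeper together are therefore equivalent to a single type of probability $1-\beta$ that plays $\sigma_i$ and pays $\pi$.

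\medskip
\noindent\textbf{How a forger starts.}
For a pure strategy $z$ and a string $h$ of $i$'s signals, let $f_z(h)$ be the probability that $\delta_i<\infty$ in idle play, given that $z_i=z$ and that $i$'s signals begin with $h$. Let $\lambda_0(z)=f_z(\varnothing)/(2p)$. The forger selects $z$ with probability $\sigma_i(z)(1-s+s\lambda_0(z))$. By \eqref{eq:chi}, these probabilities sum to at most one. With the remaining probability it never starts.

Having selected $z$, the forger keeps a \emph{record} of actions and signals, to which it applies $z$. Suppose that in period $t$ the recorded signals are $h$ and that $z$ has so far prescribed only path actions, including in period $t$. The forger plays $\bar a_i^t$. Let
\[
\lambda_t(y)=f_z(hy)/f_z(h),
\]
with $\lambda_t\equiv1$ if $f_z(h)=0$. Then $\sum_yq_i(y\mid\bar a^t)\lambda_t(y)=1$, and so $\lambda_t\le C$. With probability $1-s$ the forger records its true signal. With probability $s$ it records an independent draw from $q_i(\cdot\mid\bar a^t)\lambda_t(\cdot)$.

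Suppose now that $z$ first prescribes an action off the path in period $t$. Along the record, $\prod_{r=0}^{t-1}\lambda_r=1/(2p)$. Since $1-s+s\lambda\ge\lambda^s$,
\[
\Lambda_t:=\prod_{r=0}^{t-1}(1-s+s\lambda_r)\ge(2p)^{-s}\ge\Lambda .
\]
If $t\le kM$, the forger of rank $k$ \emph{starts} in period $t$ with probability $\Lambda/\Lambda_t$. This is its only chance to start. Let $t^*$ be its starting time. A forger that never starts follows the path throughout and pays zero.

\medskip
\noindent\textbf{How a forger plays.}
From period $t^*$ to the end of block $k$, the forger's \emph{intended} action is the one that $z$ prescribes. In blocks $k+1,\dots,k+\ell$ it is the path action. (Blocks beyond $K$ are ignored.) In each of these periods the forger independently \emph{audits} with probability $s$: it plays an action drawn from the uniform distribution $\alpha_i^{u}$ in place of the intended one. It records the intended action and the true signal. From now on $a_i^t$ denotes the intended action, also in the definitions of $G_b$, $S_b$ and lapses.

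After block $k+\ell$ there are no audits. The forger keeps an account $\pi$ for $j$ with $n=\min\{k+\ell,K\}$. It follows the path until the corresponding time $\zeta$, and draws its actions independently from $m_i$ afterwards.

\medskip
\noindent\textbf{How a forger pays.}
By Assumption \ref{a2}, the distributions of the pair (audit action, signal) induced by the different $a_j$ are linearly independent. So for every function $f_t$ on $A$ and every $a_i^t$, there is a function $\psi$ of this pair whose mean is $f_t(a_i^t,a_j)$ for each $a_j$, with $|\psi|\le C\max|f_t|$. The forger estimates $f_t(a^t)$ by $\psi/s$ if it audits in period $t$, and by $0$ if it does not. This estimate is unbiased, and both its absolute value and its variance are at most $C/s$ for the bounded functions used below. For $t<t^*$ it uses $f_t(\bar a^t)$ as the estimate.

Summing over a block $b\le k+\ell$ gives estimates $\hat G_b$, $\hat D_b$ and $\hat S_b$. It also gives an estimate $\hat W_b$ of $j$'s expected payoff
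\[
W_b=\sum_t\big[(1-s)u_j(a^t)+s\,u_j(\alpha_i^{u},a_j^t)\big].
\]
Let $I$ indicate that $\hat S_b>-2\eta M$ for every predecessor $b$ of $k$. Let $J$ indicate that $\hat G_k>(\lv_i+\eta)M$ and, in addition, either $\hat D_k>\eta M$ or $\hat S_b\le-4\eta M$ for some predecessor $b$ of $k$. The forger pays
\begin{equation}\label{eq:pay}
-\sum_{b=k}^{\min\{k+\ell,K\}}\hat W_b\;-\;I\hat D_k\;-\;J\;+\;\pi ,
\end{equation}
truncated to $[-C_0M,C_0M]$.

\subsubsection{The Forgery Lemma}

Fix $(\sigma_1,\sigma_2)\in\Sigma_1\times\Sigma_2$. Let $\P$ be the law of play when $\sigma_1$ meets $\sigma_2$. Under $\P$, the record of $i$ is his true history. Let
\[
F_i=\{\delta_i<\infty,\ \delta_i\le\chi_j\}.
\]
Let $\Q(E)$ be the probability of $E\cap\{t^*<\infty,\ t^*\le\chi_j\}$ when $\sigma_j$ meets $i$'s forger of rank $K$.

\begin{lemma}[Forgery Lemma]\label{l:forge}
\begin{enumerate}
\item[(a)] The total mass of $\Q$ is at most $2\Lambda p$.
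\item[(b)] $\P_0(\delta_i<\infty,\ \chi_j<\infty)\le5p/\Lambda$.
\item[(c)] If $E$ is determined by $z_1$, $z_2$, the record of $i$ and the history of $j$, then
\[
\P(F_i\cap E)\le\frac4\Lambda\,\Q(E)+pT^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z$ and a string $h$ of length $t-1$ after which $z$ first leaves the path. Suppose that $j$ follows the path. In period $r<t$, the forger records $h_r$ and $j$ observes $y_j^r$ with probability
\[
(1-s)\,q(h_r,y_j^r)+s\lambda_r\,q_i(h_r)q_j(y_j^r)=q(h_r,y_j^r)\,(1-s+s\lambda_r)(1+e_r),
\]
where all distributions are conditional on $\bar a^r$, and
\[
e_r=\frac{s\lambda_r}{1-s+s\lambda_r}\left(\frac{q_i(h_r)q_j(y_j^r)}{q(h_r,y_j^r)}-1\right).
\]
Multiply over $r<t$, and include the probabilities of selecting $z$ and of starting. The factor $\Lambda_t$ cancels. Hence the probability that the forger selects $z$, records $h$ and starts, while $j$ observes $y_j^1,\dots,y_j^{t-1}$, is
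\begin{equation}\label{eq:density}
\Lambda R\cdot\P_0\big(z,h,y_j^1,\dots,y_j^{t-1}\big),\qquad\text{where }R=\prod_{r=1}^{t-1}(1+e_r).
\end{equation}

Under $\P_0$, given $(z,h)$, the $e_r$ are independent. By Assumption \ref{a1} they have mean zero and satisfy $|e_r|\le Cs$. So $R$ has conditional mean one, and summing \eqref{eq:density} gives $\Lambda\P_0(\delta_i<\infty)\le2\Lambda p$. This proves (a).

Next, $\log R\ge\sum_re_r-\sum_re_r^2$, and $\sum_re_r^2\le Cs^2T=CT^{-1/3}$. By \eqref{eq:freedman}, the conditional probability of $R<\frac12$ given $(z,h)$ is negligible.

For (b), let the rank-$K$ forger make its draws during idle play without acting on them. This does not affect $j$, so $\chi_j<\infty$ has probability at most $2p$. The density $\Lambda R$ in \eqref{eq:density} is unchanged when we add $z_j$ and $j$'s later idle signals, which are independent of the rest. Therefore
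\[
\tfrac12\Lambda\,\P_0\big(\delta_i<\infty,\ \chi_j<\infty,\ R\ge\tfrac12\big)\le2p .
\]
The event $\{\delta_i<\infty,\ R<\frac12\}$ has probability at most $p$ times a negligible factor. This proves (b).

For (c), note that from the starting period on, $a^r$ is the same function of the record and of $j$'s history under $\Q$ as under $\P$. Audits multiply the probability of the signal pair $y^r$ by $1+e'_r$, where
\[
e'_r=s\left(\frac{q(y^r\mid\alpha_i^{u},a_j^r)}{q(y^r\mid a^r)}-1\right).
\]
The condition $t\le\chi_j$ depends only on $z_j$ and on $j$'s signals before $t$. Thus $\Q$ has density $\Lambda RR'$ with respect to the restriction of $\P$ to $F_i$, where $R'=\prod_{r\ge\delta_i}(1+e'_r)$. Under $\P$, the $e'_r$ are martingale differences bounded by $Cs$. As above, $R'<\frac12$ has negligible probability given the past at $\delta_i$. So the density is at least $\Lambda/4$ on $F_i$, except on a set of $\P$-probability at most $pT^{-2}$.
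\end{proof}

\subsubsection{Incentives against forgers}

Let $E_k$ be the event that $\omega_j$ lies in block $k$ or that $j$ lapses in block $k$. Let $\Delta_k(\tau)$ be $j$'s expected gain, including payments, from replacing $\sigma_j$ by $\sigma_j^\tau$ against the forger of rank $k$.

\begin{lemma}\label{l:switch}
For every switching time $\tau$ and every $k$,
\[
\Delta_k(\tau)\ \ge\ \Q\big(\{\tau\text{ in block }k\}\cap E_k\big)-CT\,\Q(\tau\text{ before block }k)-CTp .
\]
\end{lemma}

\begin{proof}
We compare the \emph{original} play, under $\sigma_j$, with the \emph{switched} play, under $\sigma_j^\tau$. Let $H=\{t^*\le kM,\ t^*\le\chi_j\}$. Outside $H$ the two plays differ only if $\chi_j<\infty$, which costs at most $CTp$. On $H$ they coincide before period $t_0=\max\{t^*,\tau\}$.

The forgers of ranks $k$ and $K$ behave identically through block $k$. Also, $E_k$ cannot occur if both players follow the path through block $k$. So in the original play, $H\cap\{\tau\text{ in block }k\}\cap E_k$ has probability $\Q(\{\tau\text{ in block }k\}\cap E_k)$, and $H\cap\{\tau\text{ before block }k\}$ has probability at most $\Q(\tau\text{ before block }k)$. On the latter event we bound the loss by $CT$. It remains to study
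\[
H'=H\cap\{\tau<\infty,\ \tau\text{ in block $k$ or later}\},
\]
an event that is determined at the start of period $t_0$.

\medskip
\noindent\textbf{Step 1: Statistical errors.}
Call a play \emph{accurate} if all of the following hold.
\begin{enumerate}
\item[(i)] Each of the forger's block estimates differs from its target by less than $\eta M/2$.
\item[(ii)] $|X_{j,b}-S_b|<\eta M/2$ for every block $b$.
\item[(iii)] If the standard rule is in force throughout block $k$ and prescribes $m_j$, then $G_k\le(\lv_i+\eta/2)M$.
\item[(iv)] $|X_{i,b}|<\eta M$ in each block $b>k+\ell$ in which $j$ follows the path. Moreover, $\sum_{t>\zeta}[u_j(a^t)-u_j(\bar a^t)]\le2M$, where $\zeta$ refers to the forger's account.
\end{enumerate}
On $H$, given the past at $t^*$, each of the two plays is inaccurate with negligible probability. This follows from \eqref{eq:freedman} in each case. For (i), the estimates are exact before $t^*$, and the bound for the later periods is $2\exp(-csM)$. For (ii), the periods before $t^*$ contribute less than $\eta M/4$ because $t^*\le\nu_j$, audits bias the sum by at most $2\bar xsM$, and the rest is a sum of bounded martingale differences. For (iii) and (iv), a minmaxed player's conditional expected payoff is at most his minmax value, $U_j\ge\lv_jM$, and $\xi_{i,t}=0$ when $j$ follows the path.

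In an accurate play, \eqref{eq:pay} is not truncated. Every quantity below is bounded by $CT^2$, and $H$ has probability at most $2\Lambda p$. So ignoring the truncation, or ignoring inaccurate plays in any one inequality, causes an expected error of at most $p$.

\medskip
\noindent\textbf{Step 2: Payoffs through block $k+\ell$.}
On $H'$, payoffs before block $k$ are the same in both plays. In blocks $k,\dots,k+\ell$, player $j$ receives his stage payoff less the forger's estimate of it. These terms are the same in both plays before $t_0$, and have conditional mean zero from $t_0$ on. They contribute nothing to the gain.

\medskip
\noindent\textbf{Step 3: The fine $I\hat D_k+J$.}
If $\tau$ is after block $k$, the fine is the same in both plays. Suppose that $\tau$ is in block $k$. The indicator $I$ is determined at $t_0$, so by the argument of Step 2 we may replace the fine by $ID_k+J\ge0$. In an accurate play $|\hat S_b-X_{j,b}|<\eta M$ for each predecessor $b$, which gives
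\[
\text{block $k$ is quiet for $j$}\ \Longrightarrow\ I=1\ \Longrightarrow\ \text{the standard rule prescribes the path in block $k$.}
\]

Take an accurate original play. If $\omega_j$ is in block $k$, then $I=1$ and $D_k\ge1$. If $j$ lapses in block $k$, then $J=1$ by (i). So the fine is at least one on $E_k$.

Take an accurate switched play. All of block $k$ is played as the standard rule prescribes. This is also true when $\tau=\omega_j$, because the block is then quiet and $j$ followed the path in it before $\tau$. If the rule prescribes the path, then $D_k=0$, $\hat D_k<\eta M$, and $\hat S_b>-4\eta M$ for every predecessor, so the fine is zero. If it prescribes $m_j$, then $I=0$, and $J=0$ by (i) and (iii).

The fine therefore contributes at least $\Q(\{\tau\text{ in block }k\}\cap E_k)-Cp$ to the gain.

\medskip
\noindent\textbf{Step 4: Payoffs after block $k+\ell$, and the account.}
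Apply Claim \ref{cl:account} to the forger's account, with the roles of the players exchanged. Up to a constant, the remaining payoff is $\Pi$. The value $Z_{t_0-1}$ is the same in both plays.

In an accurate original play, $\Pi\le Z_N$ by (iv) and Claim \ref{cl:account}(b). Since $Z$ is a supermartingale, $\E[\Pi;H']\le\E[Z_{t_0-1};H']+p$.

In an accurate switched play, both players follow the path in every block $b>k+\ell$. To see this, argue by induction on $b$. The forger's intended actions are on the path in each predecessor of $b$, so $S$ vanishes there. By (ii), block $b$ is quiet for $j$, and so he follows the path in it. By (iv), $|X_{i,b}|<\eta M$, so the forger does not flag it. Claim \ref{cl:account}(a) and (c) now show that $\Pi=Z_N$ and that every conditional mean increment of $Z$ is zero along such a play. Hence $\E[\Pi;H']\ge\E[Z_{t_0-1};H']-2p$ in the switched play.

Adding the contributions of Steps 2--4 proves the lemma.
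\end{proof}

\subsubsection{Proof of Theorem \ref{t1}}

Given $\sigma_i\in\Sigma_i$, let the normal type of $i$ play $\sigma_i$, and let the commitment type be built from $\sigma_i$ as above. A forger depends on $\sigma_i$ only through its initial selection of $z$. So $j$'s expected payoff is linear in his own strategy and affine in $\sigma_i$. By Kakutani's theorem, there is a pair $(\sigma_1,\sigma_2)\in\Sigma_1\times\Sigma_2$ such that each $\sigma_j$ is optimal within $\Sigma_j$. Fix such a pair.

\begin{lemma}\label{l:response}
For each $i$, $\ \P\big(F_i\cap\{\omega_j<\infty\text{ or $j$ lapses in some block}\}\big)\le CpT^{-2}$.
\end{lemma}

\begin{proof}
Let $E_k'=E_k\cap\{\tau_k<\infty\}$. The strategy $\sigma_j^{\tau_k}$ lies in $\Sigma_j$, so it does no better than $\sigma_j$. Against $\sigma_i$, the switch matters only if $\chi_1$ or $\chi_2$ is finite, and so it costs at most $CTp$. By Lemmas \ref{l:forge}(a) and \ref{l:switch}, its gain is at least $-CTp$ against ranks below $k$, at least $\Q(E_k')-CTp$ against rank $k$, and at least $-CT\Lambda p$ against ranks above $k$. Therefore
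\[
\beta_k\Q(E_k')\le CTp\,(1+\beta_kT^{-3}\Lambda).
\]
Since $\beta_kT^{-3}\Lambda\ge1$, we obtain $\Q(E_k')\le C\Lambda pT^{-2}$.

If $\omega_j$ lies in block $k$, then $E_k'$ occurs. If $\omega_j=\infty$ and $j$ lapses in block $k$, then $E_k'$ occurs as well. Applying Lemma \ref{l:forge}(c) to $\bigcup_kE_k'$ completes the proof.
\end{proof}

\begin{lemma}\label{l:slack}
For each $i$, $\ \varphi(\sigma_i)<p$.
\end{lemma}

\begin{proof}
Suppose that $\varphi(\sigma_i)=p$. We show that $i$ strictly prefers $\sigma_i^{\omega_i}$, which lies in $\Sigma_i$.

Consider first $j$'s forgers. Apply Lemma \ref{l:switch} with the roles exchanged, and let $Q_k$ be the mass that the corresponding measure gives to $\{\omega_i\text{ in block }k\}$. The total gain against forgers is at least
\[
\sum_kQ_k\Big(\beta_k-CT\sum_{k'>k}\beta_{k'}\Big)-C\beta Tp\ \ge\ -CpT^{-2}.
\]

Against the normal type and the bookkeeper, $i$'s payoff is a constant plus $\Pi$, where $\Pi$ refers to the account with $n=0$. Let $F=F_i\cap\{\delta_i\le\nu_i\}$.

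Outside $F$, the switch matters only if $\omega_i<\infty$. In that case either $\nu_1$ or $\nu_2$ is finite, or $\delta_j<\delta_i$ and $F_j$ occurs. By \eqref{eq:chi} and Lemma \ref{l:response}, this has probability at most $CpT^{-2}$, and so it costs at most $Cp/T$.

On $F$ we have $\omega_i=\delta_i\le\zeta$. Consider the original play, and suppose that $\omega_j=\infty$ and $j$ never lapses. All blocks through period $\zeta$ are quiet for $j$, so he follows the path until $\zeta$. Claims \ref{cl:lapse} and \ref{cl:account}(b) then give $\Pi\le Z_N$. By Lemma \ref{l:response}, the other plays in $F$ have probability at most $CpT^{-2}$. In period $\delta_i$, player $i$ leaves the path, while $j$ follows it if $\chi_j=\infty$. By Lemma \ref{l:forge}(b), the event $F\cap\{\chi_j=\infty\}$ has probability at least $p-5p/\Lambda$. So Claim \ref{cl:account}(a) yields
\[
\E[\Pi;F]\le\E[Z_{\delta_i-1};F]-gp+Cp/T .
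\]

Now consider the switched play on $F$. If $\chi_j=\nu_i=\infty$, it coincides with idle play, and $\Pi$ is the sum of $j$'s idle scores. The expectation of that sum on $F$ is $\E[Z_{\delta_i-1};F]$, because the idle scores from period $\delta_i$ on have conditional mean zero. The part of $F$ where $\chi_j$ or $\nu_i$ is finite has probability at most $5p/\Lambda+e^{-cT}$. So in the switched play,
\[
\E[\Pi;F]\ge\E[Z_{\delta_i-1};F]-Cp/T .
\]

The overall gain is at least $(1-\beta)gp-Cp/T$, which is positive for large $T$. This contradicts the optimality of $\sigma_i$ within $\Sigma_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Lemma \ref{l:slack}, mixing $\sigma_i$ with a small weight on any other strategy gives an element of $\Sigma_i$. Payoffs are linear, so $\sigma_i$ is optimal among all strategies. Hence $(\sigma_1,\sigma_2)$, followed by $\alpha^*$, is a Nash equilibrium of $\Gamma(T,\varepsilon,\mu)$. By \eqref{eq:chi}, two normal types leave the path with probability at most $4p$; the bound is strict by Lemma \ref{l:slack}. Each normal type's average payoff is therefore within $\theta+\varepsilon+o(1)$ of $v_i$.

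To reach the accuracy required by Definition \ref{d1}, carry out the construction with $\theta'=\theta/3$ and $\varepsilon'=\min\{\varepsilon,\theta/3\}$. Let the commitment type use the constructed strategy with probability $\varepsilon'/\varepsilon$, and the normal type's strategy otherwise. Each player then faces the same mixture as in the game with prior $\varepsilon'$.

Finally, the outcome is that of a sequential equilibrium, by a standard argument \citep[see][]{Sek}. Under Assumption \ref{a1}, every history of player $i$ has positive probability once he takes the actions in it. His beliefs there are given by Bayes' rule and are continuous in the opponent's strategy, so they are consistent. His play is already optimal at histories that his own strategy can reach. At the others, replace it by optimal continuation play. This changes neither the outcome nor the problem that his opponent faces.
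\end{proof}

\subsection{Necessity: Proof of Theorem \ref{t2}}

Let $v$ be attainable, and take an equilibrium and a path as in Definition \ref{d1} with $\varepsilon=\theta$. A normal player secures $\lv_i$ in each period by best replying to the conditional distribution of his opponent's current action. So $v_i\ge\lv_i-\theta$.

Since $A$ is finite, there is $g_0>0$ such that every profile that is not enforceable has an undetectable deviation gaining at least $g_0$. Let $n_i$ be the number of periods $t\le N$ in which $i$ has such a deviation from $\bar a^t$. Suppose that $i$ ignores his signals, plays these deviations independently in those periods, and follows the path in the others.

As long as $j$ stays on the path, his signals have the same law as if $i$ had followed it. So the normal type of $j$ stays on the path through period $N$ with probability at least $1-\theta$. The deviation thus earns a total of at least $\sum_{t\le N}u_i(\bar a^t)+g_0n_i-2\theta T$. The equilibrium total is within $3\theta T$ of $\sum_{t\le N}u_i(\bar a^t)$. Hence $g_0n_i\le5\theta T$.

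The average payoff of the path is within $O(\theta)$ of $v$, and all but a fraction $O(\theta)$ of its profiles are enforceable. Letting $\theta\to0$ shows that $v$ is individually rational and lies in $V^e$.

For the last statement, fix $q$, $a$ and $i$. The action $a_i$ and the undetectable deviations form a polytope that does not depend on $u$ and has $a_i$ as a vertex. If $a$ is enforceable but not strictly so, then for some $i$ another vertex $\alpha_i$ satisfies $u_i(\alpha_i,a_j)=u_i(a)$. This is one of finitely many nontrivial linear equations in $u$. \qed

\subsection{Coarse Signals: Proof of Theorem \ref{t3}}

The feasible set is a polytope. So an efficient payoff $v$ maximizes some linear functional with strictly positive weights, and it is a convex combination of vertices that maximize the same functional. Let $u(a)$ be such a vertex. Adding a small multiple of a functional that exposes this vertex, we obtain weights $w_1,w_2>0$ for which $u(a)$ is the unique maximizer.

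By hypothesis, $u(b,a_j)\ne u(a)$ for every $b\ne a_i$. Hence $w\cdot u(\alpha_i,a_j)<w\cdot u(a)$ for every $\alpha_i\ne a_i$. If $\alpha_i$ is undetectable, then $u_j(\alpha_i,a_j)=u_j(a)$ because payoffs are observed, and so $u_i(\alpha_i,a_j)<u_i(a)$. Thus $a$ is strictly enforceable, $v\in V^s$, and Theorem \ref{t1} applies.

Finally, suppose that $q_i(\cdot\mid a_i,\alpha_j)=q_i(\cdot\mid a_i,\alpha_j')$ for all $a_i$. Since payoffs are observed, $u_i(\cdot,\alpha_j)=u_i(\cdot,\alpha_j')$. Affine independence then gives $\alpha_j=\alpha_j'$, which is Assumption \ref{a2}. \qed

\end{document}
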